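\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Out}{Out}

\begin{document}
\title{A Local-to-Global Theorem for Disjoint Boxes:\\
Closest Pairs in $\ell_\infty$ and Roundtrip Diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Akmal and Wein list roundtrip diameter among the problems held back by our poor understanding of shortest paths in directed graphs. A $2$-approximation takes near-linear time. The evidence that no smaller ratio is possible in truly subquadratic time is a reduction, due to Abboud, Dalirrooyfard, Li, and Vassilevska Williams, from constant-factor approximation of the closest pair in $\ell_\infty$. For that problem, on $n$ points in $d$ dimensions, the best ratio in truly subquadratic time has been Indyk's $O(\log\log d)$ since 1998.

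We show that a constant ratio is possible. In $O(d^2n^{1.94})$ expected time we find a $2$-approximate closest pair in $\ell_\infty$, and $3$-approximate nearest neighbors for a batch of $n$ queries. Both constants are optimal unless \textsf{Orthogonal Vectors} has a truly subquadratic algorithm. The algorithms come from a local-to-global theorem: if most pairs in a family of boxes are disjoint, then one can quickly compute a single low-rank matrix that accepts every point--box incidence and is small on most other pairs.

We then give new evidence that the ratio $2$ is nevertheless optimal for roundtrip diameter. A truly subquadratic $(2-\eps)$-approximation, even for unweighted graphs, would beat exhaustive search by an exponential factor on $\forall\exists$-quantified Boolean formulas with two equal blocks of variables.
\end{abstract}

\section{Introduction}

How much can a few shortest path computations reveal about all the other shortest paths in a directed graph? In their paper on congested shortest paths, Akmal and Wein \cite[Section 1.3]{AW22} collect problems that are much better understood in undirected graphs than in directed ones. Two of them have since been solved: the next-to-shortest path problem \cite{CWZ25}, and $k$ disjoint shortest paths for fixed $k$ \cite{Ami26,CQW26,LRS26}. Another, which they regard as the most poorly understood version of the diameter problem, is to approximate the \emph{roundtrip diameter}
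\[
\max_{u,v}\ \bigl(\dist(u,v)+\dist(v,u)\bigr).
\]
Searching to and from one node gives a $2$-approximation. No smaller constant is known to be achievable on graphs with $m$ edges in \emph{truly subquadratic} time, meaning $O(m^{2-\delta})$ for a constant $\delta>0$.

Our starting point is the following explanation of this gap.

\begin{theorem}[\cite{ADLV23}]\label{thm:adlv}
Let $\alpha\ge2$ and $\eps>0$. A truly subquadratic $(2-1/\alpha-\eps)$-approximation for the roundtrip diameter of unweighted graphs implies a truly subquadratic $\alpha$-approximation for the $\ell_\infty$ closest pair among $n$ points in dimension $n^{o(1)}$.
\end{theorem}

The $\ell_\infty$ norm arises naturally here. Label each node by its vector of distances from a few landmarks. If the best roundtrip between two nodes that visits a landmark in each direction is nearly twice the roundtrip diameter, then their labels nearly agree in every coordinate, up to a common shift.

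Abboud, Dalirrooyfard, Li, and Vassilevska Williams \cite{ADLV23} observe that Theorem~\ref{thm:adlv} would settle roundtrip diameter if the closest pair admitted no truly subquadratic constant-factor approximation. Our main result is that it does admit one, so Theorem~\ref{thm:adlv} gives no obstruction for any $\alpha>2$. Our second result obtains the threshold $2$ for roundtrip diameter from a different problem.

\subsection{Structural Results}

A \emph{box} in $\R^d$ is a product of $d$ nonempty bounded open intervals. If two boxes are disjoint, a single coordinate shows it, but the coordinate depends on the pair. This suggests a question:

\begin{center}\emph{Can tests that separate boxes two at a time be combined into one small test for all of them?}\end{center}

We show that they can, if the size of a test is measured by matrix rank. Write $M_x$ for row $x$ of a matrix $M$, and $\norm{M_x}$ for its Euclidean length.

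\begin{theorem}[Disjoint boxes]\label{thm:struct}
Let $\zeta$ be a power of two with $n^{-1/4}\le\zeta\le1$. Let $X$ be a family of at most $n$ boxes in $\R^d$, each meeting at most $\zeta^4n$ members of $X$, and let $Y$ be a family of at most $n$ points. A randomized algorithm running in $\tO(dn\zeta^{-14})$ time computes matrices $U,V$ with $O(\zeta^{-3})$ columns such that $M=UV^\top\in\R^{X\times Y}$ satisfies:
\begin{enumerate}
\item $M_{xy}=1$ whenever the point $y$ lies in the box $x$, and
\item with high probability, $\sum_{x\in X}\min\{n,\norm{M_x}^2\}=O(d\zeta n^2\log n)$.
\end{enumerate}
\end{theorem}

The second property says that the mean squared entry of $M$ is $\tO(d\zeta)$ outside a few exceptional rows. Such a matrix is easy to build by hashing once the incidences are known. The content of the theorem is that it can be computed without knowing them.

\subsection{Closest Pair and Nearest Neighbor Problems}

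\subsubsection{Background}

\begin{mdframed}
\textsf{$\alpha$-Closest Pair}: Given $n$ points in $\R^d$, find two of them whose $\ell_\infty$ distance is at most $\alpha$ times the minimum.

\medskip\noindent
\textsf{$\alpha$-Nearest Neighbors}: Given $n$ data points and $n$ query points in $\R^d$, find for every query a data point whose $\ell_\infty$ distance to it is at most $\alpha$ times the minimum.
\end{mdframed}

Both problems can be solved exactly in $O(dn^2)$ time. Indyk \cite{Ind01} gave a nearest neighbor data structure that solves them in $n^{2-\Omega(1)}\operatorname{poly}(d)$ time with $\alpha=O(\log\log d)$. He also obtained $\alpha=3$, but with $n^{O(\log d)}$ space. Andoni, Croitoru, and P\u{a}tra\c{s}cu \cite{ACP08} proved that his $\log\log d$ tradeoff is optimal for deterministic decision trees.

Reductions from \textsf{Orthogonal Vectors} apply to \textsf{$\alpha$-Closest Pair} for $\alpha<2$ \cite{DKL19} and to \textsf{$\alpha$-Nearest Neighbors} for $\alpha<3$ \cite{Ind01}. The triangle inequality prevents reductions of this kind from going further \cite{Rub18}. Appendix~\ref{app:rel} discusses other related work.

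\subsubsection{Algorithmic Results}

We show that truly subquadratic algorithms begin exactly where these reductions stop.

\begin{theorem}[Main result]\label{thm:main}
\textsf{$2$-Closest Pair} and \textsf{$3$-Nearest Neighbors} can be solved, with high probability, in $O(d^2n^{1.94})$ expected time.
\end{theorem}

This follows from an exact algorithm for locating points in boxes.

\begin{theorem}[Point location]\label{thm:locate}
Suppose we are given $n$ points and $n$ boxes in $\R^d$, and $P$ pairs of the boxes intersect. All point--box incidences can be listed, with high probability, in $O(d^2n^{1.94}+dPn^{0.27})$ expected time.
\end{theorem}

We have not optimized the exponents. The algorithms use fast matrix multiplication and need the queries in a batch. They do not give a data structure with sublinear time for a single query.

\subsection{Roundtrip Diameter in Directed Graphs}\label{sec:intrort}

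Besides Theorem~\ref{thm:adlv}, it is shown in \cite{ADLV23} that ratios below $5/3$ need essentially quadratic time under the All-Nodes $k$-Cycle hypothesis. After Theorem~\ref{thm:main}, one might hope for a truly subquadratic algorithm with a ratio between $5/3$ and $2$. The following problem stands in the way.

\begin{mdframed}
\textsf{$\forall\exists$-Formula}: Given a Boolean formula $F$ on $2N$ variables, decide whether for every $a\in\{0,1\}^N$ there is $w\in\{0,1\}^N$ with $F(a,w)=1$.
\end{mdframed}

\begin{theorem}[Roundtrip diameter]\label{thm:rt}
Let $\eps,\delta\in(0,1)$. If the roundtrip diameter of unweighted directed graphs can be $(2-\eps)$-approximated in $O(m^{2-\delta})$ time, then \textsf{$\forall\exists$-Formula} can be solved in $2^{(2-\delta)N+o(N)}$ time for formulas of size $2^{o(N)}$.
\end{theorem}

Exhaustive search takes $2^{2N+o(N)}$ time, and we know of no exponential improvement even for formulas of polynomial size. (The subexponential satisfiability algorithms announced in October 2026 are stated for CNF formulas of bounded width; see \cite{Chu26}.) Hardness of \textsf{$\forall\exists$-Formula} is a less studied assumption than hardness of formula satisfiability. We were unable to obtain the threshold $2$ from the latter, or from the All-Nodes $k$-Cycle hypothesis.

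\paragraph*{Structural Lemma for Roundtrips}
The proof isolates a reachability property that forces a gap of $2$.

\begin{definition}[Two-Sided System]
A \emph{system} is a directed acyclic graph $H$ with a set of at least two \emph{queries}. Each query $a$ has a set $\In(a)$ of \emph{entry} nodes and a set $\Out(a)$ of \emph{exit} nodes, and is \emph{closed} if some entry reaches some exit. The system is \emph{two-sided} if, for every query $a$, every node of $H$ is reachable from $\In(a)$ or reaches $\Out(a)$. Its \emph{size} is $|V(H)|+|E(H)|+\sum_a(|\In(a)|+|\Out(a)|)$.
\end{definition}

\begin{lemma}[Gap Lemma]\label{lem:gap}
Consider a two-sided system of size $m_0$ in which every path has at most $h$ nodes, and $\In(a)\cap\Out(b)\ne\emptyset$ for all distinct queries $a,b$. For any integer $\Lambda\ge1$, we can build in $O(\Lambda m_0)$ time a strongly connected unweighted graph whose roundtrip diameter is at most $2\Lambda+2h$ if all queries are closed, and at least $4\Lambda$ otherwise.
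\end{lemma}

\section{Preliminaries}\label{sec:pre}

Input coordinates are added, subtracted, and compared in unit time. All other arithmetic is on numbers with $\operatorname{polylog}n$ bits. We assume $d\le n$; for larger $d$, exhaustive search already proves Theorems~\ref{thm:main} and~\ref{thm:locate}. The notation $\tO$ hides factors polylogarithmic in $n$, and ``with high probability'' means with probability $1-n^{-c}$ for any desired constant $c$.

A \emph{rectangle} is a set $A\times B$ of matrix positions, and $Z[A,B]$ is the corresponding submatrix of $Z$. We use Coppersmith's theorem \cite{Cop97} that an $s\times r$ matrix and an $r\times s$ matrix can be multiplied in $s^{2+o(1)}$ time when $r\le s^{0.29}$.

\subsection{Schatten Norms}

For a matrix $Z$, let $\norm{Z}_p$ be the $\ell_p$ norm of its singular values. Thus $\norm{Z}_2^2$ is the sum of the squared entries. Let $\norm{Z}_{\rm op}$ be the largest singular value, and let $\langle Z,Z'\rangle=\tr(Z^\top Z')$. We need the following standard facts; see \cite{Bha97} for the first two and \cite{McC67} for the third.
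\begin{enumerate}
\item[(S1)] Deleting rows or columns does not increase any of these norms. H\"older's inequality gives $\norm{ZZ'}_2\le\norm{Z}_6\norm{Z'}_3$ and $\langle Z,Z'\rangle\le\norm{Z}_3\norm{Z'}_{3/2}$.
\item[(S2)] (Pinching.) If $G$ is square, $A_1,A_2,\dots$ are disjoint, and $p\ge1$, then $\sum_j\norm{G[A_j,A_j]}_p^p\le\norm{G}_p^p$.
\item[(S3)] (Clarkson--McCarthy.) For $1\le p\le2$, we have $\norm{Z+Z'}_p^p+\norm{Z-Z'}_p^p\le2\norm{Z}_p^p+2\norm{Z'}_p^p$.
\end{enumerate}

\begin{definition}[Potential and Root]
Let $K=\sum_j\sigma_ju_jv_j^\top$ be a singular value decomposition. The \emph{potential} of $K$ is $\Phi(K)=\sum_j\sigma_j^{3/2}$, and the \emph{root} of $K$ is $T=\sum_j\sigma_j^{1/2}u_jv_j^\top$.
\end{definition}

Putting $G=TT^\top=\sum_j\sigma_ju_ju_j^\top$, we have
\begin{equation}\label{eq:id}
\Phi(K)=\langle T,K\rangle=\norm{T}_3^3=\norm{G}_{3/2}^{3/2}
\qquad\text{and}\qquad KK^\top=G^2 .
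\end{equation}

\subsection{From Boxes to Nearest Neighbors}

The reduction uses the sampling argument behind the stretch-$3$ distance oracle of Thorup and Zwick \cite{TZ05}.

\begin{proof}[Proof of Theorem~\ref{thm:main} given Theorem~\ref{thm:locate}]
Here $\dist$ denotes $\ell_\infty$ distance. Form a set $L$ of landmarks by taking one fixed data point, and each other data point independently with probability $n^{-1/2}$. Compute all distances from landmarks, in $O(dn^{3/2})$ expected time. In any fixed list of data points, the expected number of points before the first landmark is at most $\sqrt n$.

For \textsf{$3$-Nearest Neighbors}, let $C_x$ be the open ball of radius $\dist(x,L)/2$ around the data point $x$. Each nonempty $C_x$ is a box. If $C_x$ meets $C_{x'}$ and has at least the same radius, then $\dist(x,x')<\dist(x,L)$. So the expected number of intersecting pairs is at most $n^{3/2}$, and Theorem~\ref{thm:locate} lists the boxes containing each query in $O(d^2n^{1.94})$ expected time. For a query $y$, return the closest point of $L\cup\{x:y\in C_x\}$. Let $x$ be a true nearest neighbor of $y$. If $y\in C_x$, the answer is exact. Otherwise $\dist(x,L)\le2\dist(x,y)$, so $\dist(y,L)\le3\dist(x,y)$.

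For \textsf{$2$-Closest Pair}, let $\rho$ be the least distance between a landmark and another input point. If $\rho=0$ we are done. Otherwise take the open balls of radius $\rho/2$ around all points. Two of them meet only if their centers are at distance less than $\rho$, in which case neither center is a landmark. Again the expected number of intersecting pairs is at most $n^{3/2}$. Theorem~\ref{thm:locate} lists all pairs at distance less than $\rho/2$. If this includes a pair of different input points, return the closest such pair. If not, the pair defining $\rho$ is a $2$-approximation.
\end{proof}

\subsection{Organization}
Section~\ref{sec:tech} explains the ideas. Section~\ref{sec:boxes} proves Theorems~\ref{thm:struct} and~\ref{thm:locate}. Section~\ref{sec:rt}, which is independent of Section~\ref{sec:boxes}, proves Lemma~\ref{lem:gap} and Theorem~\ref{thm:rt}. Appendix~\ref{app:tight} recalls the reductions that match the constants in Theorem~\ref{thm:main}.

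\section{Technical Overview}\label{sec:tech}

\subsection{Prior Work on Low-Rank Filters}

Valiant \cite{Val15} showed how to find the few large entries of a low-rank matrix in subquadratic time: add up groups of entries with random signs, and compute all the sums by fast matrix multiplication. So it is enough to find a low-rank matrix that is large on every incidence and small on average.

A natural attempt starts with the matrix $K$ whose entries all equal $1/n$. For a hyperplane perpendicular to a coordinate axis, the boxes on one side and the points on the other form a rectangle with no incidences. We may change $K$ freely there. Following Frieze and Kannan \cite{FK99}, whenever $K$ has a singular value above $\zeta$ on such a rectangle, subtract the corresponding rank-one matrix. Each step lowers $\norm{K}_2^2$ by $\zeta^2$, so the final rank is about $\zeta^{-2}$. But rank $\zeta^{-2}$ and operator norm $\zeta$ only bound the sum of squares on a rectangle by about $1$, which we knew at the start. This attempt makes no use of disjointness, so had it worked it would also have solved \textsf{Orthogonal Vectors}.

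\subsection{Disjoint Boxes}

\paragraph*{Challenge 1: Using disjointness.}
Disjointness relates two boxes, whereas $K$ relates a box to a point. We connect the two by running the same descent on the potential $\Phi(K)$. Its gradient is a multiple of the root $T$, so at the end $T$ has small operator norm on each of the rectangles. Now let $A$ and $A'$ be families of boxes on opposite sides of a hyperplane. Every point is on the wrong side for $A$ or for $A'$. Hence the block $G[A,A']$ of $G=TT^\top$ is a sum of two products, each with one small factor. Since $\norm{T}_3\le1$, H\"older's inequality bounds the \emph{sum of squares} of this block by $O(\zeta)$, with no loss depending on the rank. Such blocks cover nearly all pairs of boxes, and by \eqref{eq:id} the rows of $G$ and $K$ have equal lengths. So $K$ is small on average.

\paragraph*{Challenge 2: Many hyperplanes.}
With real coordinates we cannot afford to lose $O(\zeta)$ for each hyperplane. We arrange the hyperplanes of a coordinate in a binary tree. The blocks on one level use disjoint rows and disjoint columns, and pinching bounds the whole level by $O(\zeta)$.

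\subsection{Roundtrip Diameter}

For the Gap Lemma, we add two expensive copies of each query and one expensive hub. Two-sidedness and closedness let any two nodes share a roundtrip that makes only two expensive visits. If a query is not closed, a roundtrip through its two copies needs four.

To encode a formula, we evaluate it on $(a,w)$ along the line $a+w,a+2w,\dots$, which needs only $N+o(N)$ bits per node. Convexity prevents a path from changing $w$ on the way, as in the constructions of Behrend \cite{Beh46} and Hesse \cite{Hes03}. We claim no novelty for this way of running a computation. The work lies in making the system two-sided, since every node that is \emph{not} reachable from an entry must have a path to an exit. For this we follow each computation by its reverse, so that a node holding a wrong value can leave by recomputing the right one.

\section{Disjoint Boxes}\label{sec:boxes}

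Throughout this section, $|X|,|Y|\le n$ and $\zeta$ is as in Theorem~\ref{thm:struct}.

\subsection{Descent Lemma}

\begin{lemma}[Descent Lemma]\label{lem:descent}
Let $\mathcal R$ be a family of polynomially many rectangles in $X\times Y$. In $\tO((|\mathcal R|+1)n\zeta^{-10})$ time we can compute a matrix $K$, as a sum of $O(\zeta^{-3})$ rank-one terms, such that:
\begin{enumerate}
\item $K_{xy}=1/n$ whenever $(x,y)$ lies in no rectangle of $\mathcal R$,
\item $\Phi(K)\le1$, and
\item with high probability, the root $T$ of $K$ has $\norm{T[A,B]}_{\rm op}\le\zeta$ for every $A\times B\in\mathcal R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with all entries equal to $1/n$, so that $\Phi(K)\le1$. Call vectors $u,v$ of length at most $1$ an \emph{improving pair} if $uv^\top$ is supported on a rectangle of $\mathcal R$ and $u^\top Tv\ge\zeta/4$. As long as we can find an improving pair, we replace $K$ by $K-Z$, where $Z=(\zeta^2/64)\,uv^\top$. This preserves property 1.

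\begin{claim}
Each replacement lowers $\Phi(K)$ by at least $\zeta^3/512$.
\end{claim}
\begin{proof}
By \eqref{eq:id}, (S1), and Young's inequality,
\[
\Phi(K)+\langle T,Z\rangle=\langle T,K+Z\rangle\le\norm{T}_3\norm{K+Z}_{3/2}\le\tfrac13\Phi(K)+\tfrac23\Phi(K+Z).
\]
Thus $\Phi(K+Z)\ge\Phi(K)+\frac32\langle T,Z\rangle$. Substituting this in (S3) with $p=3/2$ gives
\[
\Phi(K-Z)\le\Phi(K)-\tfrac32\langle T,Z\rangle+2\Phi(Z)\le\Phi(K)-\frac{3\zeta^3}{512}+\frac{2\zeta^3}{512}.\qedhere
\]
\end{proof}

So property 2 always holds, and there are at most $512\zeta^{-3}$ replacements. In particular $\norm{K}_{\rm op}\le1$, and we can multiply a vector by $K$ or $K^\top$ with $O(n\zeta^{-3})$ operations.

\begin{claim}
Given $A\times B\in\mathcal R$, in $\tO(n\zeta^{-7})$ time we can either return an improving pair or give up. If $\norm{T[A,B]}_{\rm op}>\zeta$, we return a pair with high probability.
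\end{claim}
\begin{proof}
Expand $(1-z)^{-1/4}=\sum_{j\ge0}c_jz^j$, where $1=c_0\ge c_1\ge\dots>0$. Put $J=(8/\zeta)^4$ and
\[
\widetilde T=K\sum_{j<J}c_j\,(I-K^\top K)^j .
\]
A singular value $\sigma\in(0,1]$ of $K$ contributes to $T-\widetilde T$ the singular value
\[
\sigma\sum_{j\ge J}c_j(1-\sigma^2)^j\le\sigma^{1/2}(1-\sigma^2)^J\le\sigma^{1/2}e^{-J\sigma^2}\le J^{-1/4}.
\]
Hence $\norm{T-\widetilde T}_{\rm op}\le\zeta/8$. A multiplication by $W=\widetilde T[A,B]$ or $W^\top$ costs $O(n\zeta^{-7})$ operations.

Now apply the power method. For a random sign vector $g$ and $k=\lceil\log_2n\rceil+3$, let $v$ be the unit vector along $(W^\top W)^kg$ and let $u$ be the unit vector along $Wv$. With constant probability, the squared component of $g$ along a top singular vector is at least $1/2$. In that case at least half of the squared length of $v$ lies on singular values at least $\norm{W}_{\rm op}/\sqrt2$, so $u^\top Wv\ge\norm{W}_{\rm op}/2$. Make $O(\log n)$ trials, and return $u,v$ (extended by zeros) if the computed value of $u^\top Wv$ is at least $0.4\zeta$. Such a pair is improving because $0.4-1/8>1/4$. If $\norm{T[A,B]}_{\rm op}>\zeta$, a successful trial has value at least $7\zeta/16>0.4\zeta$.

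Both inequalities leave room for rounding. Since $I-K^\top K$ is a contraction, working with $b$ bits makes an error of $2^{-b}\operatorname{poly}(n)$ in each multiplication by $W$. A trial has $O(\log n)$ multiplications, $\norm{W}_{\rm op}\le1$, and in the case just considered the vectors that we normalize have length at least $\zeta^{O(\log n)}2^{-O(\log n)}$. So $b=O(\log^2n)$ suffices. We round $u,v$ to vectors of length at most $1$ before the final test. The rank-one terms are then stored exactly, and rounding does not enlarge their supports, so property 1 holds exactly.
\end{proof}

In each round we run this procedure on every rectangle, and we stop when it gives up on all of them. Property 3 then holds with high probability. There are $O(\zeta^{-3})$ rounds, which gives the running time.
\end{proof}

\subsection{Separation Lemma}

For a matrix $T\in\R^{X\times Y}$ and $A\subseteq X$, write $\mu(A)=\norm{T[A,Y]}_3^3$.

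\begin{lemma}[Separation Lemma]\label{lem:sep}
Let $G=TT^\top$ and $A,A'\subseteq X$. Suppose that $Y$ is partitioned into $Y^+$ and $Y^-$ with $\norm{T[A,Y^+]}_{\rm op}\le\zeta$ and $\norm{T[A',Y^-]}_{\rm op}\le\zeta$. Then
\[
\norm{G[A,A']}_2^2\le2\zeta\bigl(\mu(A)+\mu(A')\bigr).
\]
\end{lemma}

\begin{proof}
Put $\alpha=\mu(A)^{1/3}$ and $\beta=\mu(A')^{1/3}$. We have
\[
G[A,A']=T[A,Y^+]\,T[A',Y^+]^\top+T[A,Y^-]\,T[A',Y^-]^\top .
\]
Every matrix satisfies $\norm{Z}_6^6\le\norm{Z}_{\rm op}^3\norm{Z}_3^3$, so $\norm{T[A,Y^+]}_6\le\sqrt{\zeta\alpha}$. By (S1), the first product has $2$-norm at most $\beta\sqrt{\zeta\alpha}$. Symmetrically, the second has $2$-norm at most $\alpha\sqrt{\zeta\beta}$. Therefore
$\norm{G[A,A']}_2^2\le2\zeta(\alpha\beta^2+\alpha^2\beta)\le2\zeta(\alpha^3+\beta^3)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:struct}}

\paragraph*{The Rectangles}
Let $Q=\zeta^{-4}$, a power of two that is at most $n$. For each coordinate $i$, sort the lower and upper endpoints of all boxes, placing upper endpoints first in case of ties. Cut the list into $Q$ consecutive groups of at most $\lceil2n/Q\rceil$ endpoints. For $1\le k<Q$, choose a number $\theta_{ik}$ that is at least every endpoint in groups $1,\dots,k$ and at most every later endpoint. Define
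\begin{align*}
X^-_{ik}&=\{x:\text{the upper endpoint of $x$ is in a group}\le k\}, & Y^+_{ik}&=\{y:y_i\ge\theta_{ik}\},\\
X^+_{ik}&=\{x:\text{the lower endpoint of $x$ is in a group}>k\}, & Y^-_{ik}&=\{y:y_i<\theta_{ik}\}.
\end{align*}
Let $\mathcal R$ consist of all rectangles $X^-_{ik}\times Y^+_{ik}$ and $X^+_{ik}\times Y^-_{ik}$. None contains an incidence, since the boxes are open. Apply Lemma~\ref{lem:descent} and output $M=nK$. As $|\mathcal R|\le2d\zeta^{-4}$, the running time, the number of columns, and the first property of the theorem follow.

For the second property, assume that property 3 of Lemma~\ref{lem:descent} holds, and let $G=TT^\top$. By \eqref{eq:id},
\begin{equation}\label{eq:row}
\norm{M_x}^2=n^2\sum_{x'\in X}G_{xx'}^2 .
\end{equation}
Say that coordinate $i$ \emph{splits} the ordered pair $(x,x')$ if the upper endpoint of $x$ lies in an earlier group than the lower endpoint of $x'$. Call $x,x'$ \emph{neighbors}, written $x\sim x'$, if no coordinate splits $(x,x')$ or $(x',x)$. Every box is its own neighbor. We bound the two kinds of terms in \eqref{eq:row} separately.

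\paragraph*{Case 1: Split Pairs}
Fix a coordinate $i$ and build a complete binary tree on its $Q$ groups. For an internal node, let $A$ be the boxes whose upper endpoint lies below its left child, and $A'$ the boxes whose lower endpoint lies below its right child. Every pair split by $i$ belongs to one of these rectangles $A\times A'$. If $k$ is the last group below the left child, then $A\subseteq X^-_{ik}$ and $A'\subseteq X^+_{ik}$. So Lemma~\ref{lem:sep} applies with $Y^\pm=Y^\pm_{ik}$.

On one level of the tree the sets $A$ are disjoint. By (S2) and \eqref{eq:id},
\[
\sum_A\mu(A)=\sum_A\norm{G[A,A]}_{3/2}^{3/2}\le\Phi(K)\le1,
\]
and the same holds for the sets $A'$. Each level therefore contributes at most $4\zeta$. Summing over levels, coordinates, and the two orders of a pair gives
\begin{equation}\label{eq:far}
\sum_{x\not\sim x'}G_{xx'}^2\le8d\zeta\log_2Q .
\end{equation}

\paragraph*{Case 2: Neighbors}
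If $x$ and $x'$ are disjoint, then in some coordinate the upper endpoint of one precedes the lower endpoint of the other in the sorted list. If they are also neighbors, these endpoints share a group. So each box has at most
$\Delta=\zeta^4n+2d\lceil2n/Q\rceil=O(d\zeta^4n)$ neighbors.

Let $\nu_x=\sum_{x'\sim x}G_{xx'}^2$. As $G$ is positive semidefinite, $G_{xx'}^2\le G_{xx}G_{x'x'}$. By Cauchy--Schwarz,
\[
\sum_x\sqrt{\nu_x}\le\Bigl(\sum_xG_{xx}\Bigr)^{1/2}\Bigl(\sum_x\sum_{x'\sim x}G_{x'x'}\Bigr)^{1/2}\le\sqrt\Delta\,\tr G .
\]
The trace of $G$ is the sum of the singular values of $K$. By H\"older's inequality it is at most $(\operatorname{rank}K)^{1/3}\Phi(K)^{2/3}=O(1/\zeta)$. Since $\min\{n,n^2\nu_x\}\le n^{3/2}\sqrt{\nu_x}$, we get
\begin{equation}\label{eq:near}
\sum_x\min\{n,n^2\nu_x\}=O(\sqrt d\,\zeta n^2).
\end{equation}

Combining \eqref{eq:row}, \eqref{eq:far}, and \eqref{eq:near} gives $\sum_x\min\{n,\norm{M_x}^2\}=O(d\zeta n^2\log n)$. \qed

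\subsection{Proof of Theorem~\ref{thm:locate}}

Let $\zeta=\Theta(n^{-1/15})$ be a power of two, so that $\zeta n^2$ and $n\zeta^{-14}$ are both $\Theta(n^{29/15})$. Note that $29/15<1.94$.

\paragraph*{Removing Crowded Boxes}
Mark each box independently with probability $C\log n/(\zeta^4n)$, for a large constant $C$. Set aside every box that meets a marked box, and test it against all points. The expected number of boxes set aside is $\tO((P+n)/(\zeta^4n))$, so this takes $\tO(d(P+n)n^{4/15})$ expected time. With high probability each remaining box meets at most $\zeta^4n$ boxes. Apply Theorem~\ref{thm:struct} to the remaining boxes. In $\tO(dn^{29/15})$ time we obtain $M=UV^\top$, where $U$ and $V$ have $r=O(n^{1/5})$ columns.

\paragraph*{Finding the Large Entries}
We combine Valiant's approach \cite{Val15} with the sketch of Charikar, Chen, and Farach-Colton \cite{CCF04}. Compute all $\norm{M_x}^2$ from $V^\top V$ in $\tO(nr^2)$ time. Name the points by distinct strings of $b=\lceil\log_2n\rceil$ bits. Let $\ell_x$ be the least power of two that is at least $\max\{\zeta n,\,8b\norm{M_x}^2\}$. By Theorem~\ref{thm:struct},
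\begin{equation}\label{eq:budget}
\sum_x\min\{n,\ell_x\}=\tO(d\zeta n^2).
\end{equation}
If $\ell_x>n$, test the box $x$ against all points.

For each power of two $\ell$ between $\zeta n$ and $n$, give every point $y$ an independent uniform bucket $h(y)\in\{1,\dots,\ell\}$ and sign $s(y)\in\{\pm1\}$. For every box with $\ell_x=\ell$, bucket $\beta$, and bit position $j$, compute
\[
S(x,\beta,j)=\sum_{y:\ h(y)=\beta,\ \text{bit $j$ of $y$ is }1}s(y)\,M_{xy}.
\]
For each $x$ and $\beta$, form the string whose $j$th bit is $1$ exactly when $|S(x,\beta,j)|>1/2$. If it names a point, test that point against $x$.

Suppose $y$ lies in $x$, so $M_{xy}=1$. The contribution of the other points to $S(x,h(y),j)$ has mean zero and variance at most $\norm{M_x}^2/\ell\le1/(8b)$. By Chebyshev's inequality, all $b$ of these contributions have absolute value below $1/2$ with probability at least $1/2$. In that case we recover $y$. After $O(\log n)$ repetitions, every incidence has been found with high probability.

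\paragraph*{Running Time}
For fixed $\ell$ and $j$, the numbers $S(x,\beta,j)$ are the entries of a product of two matrices. The first consists of the $n_\ell$ rows of $U$ with $\ell_x=\ell$. The second is an $r\times\ell$ matrix of signed sums of rows of $V$, computable in $\tO(nr)$ time. Cut the product into square blocks of side $\lceil\zeta n\rceil$, padding if necessary. Since $r\le(\zeta n)^{0.29}$ for large $n$, it can be computed in $(n_\ell+\zeta n)\,\ell\,n^{o(1)}$ time. By \eqref{eq:budget}, all products take $d\zeta n^{2+o(1)}$ time, and there are $\tO(d\zeta n^2)$ tests, each costing $O(d)$. The total is $O(d^2n^{1.94})$. If one of the high-probability events fails, the time is still at most $dn^{2+o(1)}$, which does not affect the expectation. \qed

\section{Roundtrip Diameter}\label{sec:rt}

\subsection{Gap Lemma}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
Add to $H$ a hub $o$ with edges to and from every node of $H$. For each query $a$, add two nodes $a',a''$, each with edges to all of $\In(a)$ and from all of $\Out(a)$. Call the new nodes \emph{heavy}. Replace every heavy node by a directed path on $\Lambda$ nodes, entered at its first node and left at its last. All entry and exit sets are nonempty, so the graph is strongly connected. The roundtrip distance between two different nodes is the length of a shortest closed walk through both, and each visit to a heavy node adds $\Lambda$ to that length.

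Suppose all queries are closed. Each walk below makes at most two heavy visits and follows at most two paths of $H$, so its length is at most $2\Lambda+2h$.
\begin{itemize}
\item For $u,v\in V(H)$, use $u\to o\to v\to o\to u$.
\item For $a'$ and a node $v$ reachable from $\In(a)$, go from $a'$ through $H$ to $v$, then to $o$, to an exit of $a$, and back to $a'$. For any other $v\in V(H)$, two-sidedness says that $v$ reaches $\Out(a)$. Go from $a'$ to an entry, to $o$, to $v$, and through $H$ back to $a'$.
\item For $a'$ and $b'$ with $a\ne b$, go from $a'$ to $b'$ through a node of $\In(a)\cap\Out(b)$, and return through a node of $\In(b)\cap\Out(a)$.
\item For $a'$ and $a''$, use a path from $\In(a)$ to $\Out(a)$ in each direction.
\end{itemize}
The same walks work with the two copies of any query exchanged. They also cover the pairs involving $o$, and pairs within one heavy node.

Suppose instead that $a$ is not closed. Then a walk from $a'$ to $a''$ visits a heavy node in between, and so does a walk back. A closed walk through both makes at least four heavy visits.
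\end{proof}

\subsection{A Two-Sided System for a Formula}\label{sec:core}

Let $F$ have size $S=2^{o(N)}$. Put $b=\lceil\sqrt{N\log_2(SN)}\rceil$, $B=2^b$, and $D=\lceil N/b\rceil$. A \emph{digit} is an element of $\{0,\dots,B-1\}$. After adding dummy variables, view $a$ and $w$ as vectors of $D$ digits. The queries will be the vectors $a$.

By formula balancing and Barrington's theorem \cite{Spi71,Bar89}, we can construct in $\operatorname{poly}(S)$ time a sequence of instructions with the following property. Each instruction chooses a permutation of $\{1,\dots,5\}$ according to one input bit, and the composition is the identity if $F(a,w)=0$ and a $5$-cycle otherwise. Insert identity instructions so that the sequence consists of complete sweeps, each reading $(a_1,w_1),\dots,(a_D,w_D)$ in order. Let $L=\operatorname{poly}(S,N)$ be its length. Append the inverse instructions in reverse order.

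Step $\tau\in\{1,\dots,2L\}$ now reads an index $i=i_\tau$ and applies a permutation $\pi_\tau(a_i,w_i)$. Let $\sigma_\tau(a,w)$ be the state after $\tau$ steps, starting from $1$. Then $\sigma_{2L}(a,w)=1$ always, and $\sigma_L(a,w)\ne1$ exactly when $F(a,w)=1$. Let $t_{\tau,i}$ be one more than the number of steps among the first $\tau$ that read $i$. For fixed $\tau$, these numbers differ by at most one.

\paragraph*{The Core Graph}
Let $I=\{0,\dots,(2L+2)B\}$. Layer $\tau\in\{0,\dots,2L\}$ has a node $(\tau,y,e,\sigma)$ for every $y\in I^D$, $e\in\{0,\dots,(D+2L)B^2\}$, and $\sigma\in\{1,\dots,5\}$. Layer $L$ has two copies: $L^-$ ends the \emph{first half} of the graph, and $L^+$ begins the \emph{second half}. There are two kinds of edges.
\begin{itemize}
\item For step $\tau$, let $i=i_\tau$ and $t=t_{\tau-1,i}$. For every digit $j$ such that $y_i-tj$ is a digit, add the edge
\[
(\tau-1,y,e,\sigma)\ \to\ \bigl(\tau,\ y+j\mathbf 1_i,\ e+j^2,\ \pi_\tau(y_i-tj,j)(\sigma)\bigr)
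\]
if its head exists. Here $\mathbf 1_i$ is the $i$th unit vector.
\item Add $(L^-,y,e,\sigma)\to(L^+,y,e,\sigma')$ unless $\sigma=\sigma'=1$.
\end{itemize}

Fix a query $a$. The \emph{excess} of a node is $e-\sum_i(y_i-a_i)^2/t_{\tau,i}$. An edge of the second kind preserves it. With $z=y_i-a_i$, an edge of the first kind increases it by
\begin{equation}\label{eq:excess}
j^2+\frac{z^2}{t}-\frac{(z+j)^2}{t+1}=\frac{(tj-z)^2}{t(t+1)}\ge0 .
\end{equation}
For a digit vector $w$, a node is \emph{on track $w$} if its excess is zero and $y_i=a_i+t_{\tau,i}w_i$ for all $i$. The tracks are disjoint, and each has five nodes in every layer. A node on track $w$ is \emph{true} if $\sigma=\sigma_\tau(a,w)$, and \emph{false} otherwise. By \eqref{eq:excess}, an edge of the first kind out of a node on track $w$ leads to positive excess unless $j=w_i$. The edge with $j=w_i$ exists, stays on the track, and applies $\pi_\tau(a_i,w_i)$.

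Let $\In(a)$ consist of all nodes of positive excess and the true nodes of layer $0$. Let $\Out(a)$ consist of all nodes of nonpositive excess that are on no track, and the true nodes of layer $2L$.

\begin{lemma}\label{lem:core}
The core system is two-sided, and $a$ is closed if and only if $F(a,w)=1$ for some $w$.
\end{lemma}

\begin{proof}
A node on no track is an entry or an exit. On a track, the true nodes of the first half form a path from an entry, and the true nodes of the second half form a path to an exit. Because the steps are permutations, a false node of the first half reaches a false node of $L^-$, which has an edge to the true node of $L^+$. Likewise, a false node of the second half is reachable from a false node of $L^+$, which has an edge from the true node of $L^-$. So the system is two-sided.

If $F(a,w)=1$, then $\sigma_L(a,w)\ne1$, so an edge joins the two true paths of track $w$ and $a$ is closed. If there is no such $w$, consider the nodes of positive excess, the true nodes of the first half, and the false nodes of the second half. This set contains all entries and no exit, and no edge leaves it. So $a$ is not closed.
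\end{proof}

\subsection{Shrinking the Entry and Exit Sets}

The core graph is small, but its entry and exit sets are too large to list. They do have a simple description. Fix $\tau$ and let $t=\min_it_{\tau,i}$. For $p,q\in I$ define the pair of nonnegative integers
\[
f_{\tau,i}(p,q)=\Bigl(\frac{t(t+1)}{t_{\tau,i}}(p-q)^2,\ \ \mathbf 1\bigl[(p-q)/t_{\tau,i}\text{ is not a digit}\bigr]\Bigr).
\]
Whether a core node $u=(\tau,y,e,\sigma)$ is an entry or an exit of $a$ is determined by $u$ and the sum $s=\sum_if_{\tau,i}(y_i,a_i)$. Accordingly, we say that $s$ \emph{declares} $u$ an entry, an exit, or neither. All partial sums lie in a set $\Sigma$ of $\operatorname{poly}(B,L)$ integer pairs.

We compute $s$ along a path that overwrites $a$ by $y$ one coordinate at a time, in the manner of the clique-to-cycle reduction of Lincoln, Vassilevska Williams, and Williams \cite{LVW18}. Add two \emph{scanner} nodes $(\tau,k,z,s)^+$ and $(\tau,k,z,s)^-$ for all $0\le\tau\le2L$, $0\le k\le D$, $z\in I^D$, and $s\in\Sigma$. Add \emph{literal} nodes $[i={c}]$ and $[i\ne c]$ for all $i\le D$ and $c\in I$. They \emph{hold} for $a$ when $a_i=c$ and when $a_i\ne c$, respectively. Add the following edges whenever both ends exist.
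\begin{enumerate}
\item $(\tau,k-1,z,s)^+\to(\tau,k,z',s+f_{\tau,k}(z'_k,z_k))^+$ whenever $z'$ agrees with $z$ outside coordinate $k$. Join the corresponding negative nodes by the reversed edge.
\item $(\tau,k,z,s)^+\to(\tau,k,z,s')^-$ whenever $s\ne s'$.
\item $(\tau,k,z,s)^+\to[i=z_i]$ and $[i\ne z_i]\to(\tau,k,z,s)^-$ for all $i>k$.
\item For each core node $u=(\tau,y,e,\sigma)$, the edge $(\tau,D,y,s)^+\to u$ if $s$ declares $u$ an entry, and the edge $u\to(\tau,D,y,s)^-$ if $s$ declares $u$ an exit.
\end{enumerate}
The new entries of $a$ are the nodes $(\tau,0,a,0)^+$ and the literals that hold for $a$. Its new exits are the nodes $(\tau,0,a,0)^-$ and the other literals. The graph is acyclic, and its paths have $O(L)$ nodes.

\begin{lemma}\label{lem:shrink}
The new system is two-sided and has the same closed queries as the core system.
\end{lemma}

\begin{proof}
Fix $a$. Call a scanner node \emph{correct} if $z_i=a_i$ for all $i>k$ and $s=\sum_{i\le k}f_{\tau,i}(z_i,a_i)$. Among positive nodes, an edge of type 1 with a correct tail has a correct head, and every correct node with $k\ge1$ has a correct predecessor. So every correct positive node is reachable from a new entry. By reversal, every correct negative node reaches a new exit.

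Consider an incorrect positive node. If $z_i\ne a_i$ for some $i>k$, an edge of type 3 leads from it to an exit. Otherwise its sum is wrong, and an edge of type 2 leads to a correct negative node. Either way it reaches a new exit. Symmetrically, every incorrect negative node is reachable from a new entry. By the edges of type 4, every old entry is reachable from a new entry, and every old exit reaches a new exit. Each literal is an entry or an exit. With Lemma~\ref{lem:core}, this shows that the new system is two-sided and that closed queries stay closed.

Now suppose $a$ is not closed in the core system. Let $Z$ consist of the correct positive nodes, the incorrect negative nodes, the literals that hold, and the core nodes reachable within the core from an old entry. Then $Z$ contains all new entries, no new exit, and no old exit. No core edge leaves $Z$. We check the other four types.
\begin{enumerate}
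\item Positive edges preserve correctness, so the reversed edges preserve incorrectness.
\item If the tail is correct, then the head has the wrong sum.
\item If the positive node is correct, then $[i=z_i]$ holds. If $[i\ne z_i]$ holds, then the negative node is incorrect.
\item A correct positive node points only to old entries in the core. The only core nodes pointing to a correct negative node are old exits.
\end{enumerate}
So no edge leaves $Z$, and $a$ is not closed in the new system.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rt}}

The size of the new system, and the time to build it, are at most
\[
|I|^D\operatorname{poly}(B,L)=2^{N+O(b+D\log L)}=2^{N+O(\sqrt{N\log(SN)})}=2^{N+o(N)} .
\]
If queries $a$ and $\hat a$ differ in coordinate $i$, the literal $[i=a_i]$ is an entry of $a$ and an exit of $\hat a$. So Lemma~\ref{lem:gap} applies, with $h=O(L)$ and $\Lambda=\lceil2h/\eps\rceil$. It gives a graph with $2^{N+o(N)}$ edges. By Lemmas~\ref{lem:core} and~\ref{lem:shrink}, its roundtrip diameter is at most $2\Lambda+2h$ if $\forall a\,\exists w\,F(a,w)$ is true, and at least $4\Lambda$ otherwise. The ratio of these bounds is at least $2/(1+\eps/2)>2-\eps$. One call to the approximation algorithm therefore decides the formula, in $2^{(2-\delta)N+o(N)}$ time. \qed

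\appendix

\section{Related Work}\label{app:rel}

Low-rank representations combined with fast matrix multiplication give truly subquadratic $(1+\eps)$-approximations for Euclidean and Hamming closest pairs \cite{Val15,ACW16}. When $d=O(\log n)$, exact truly subquadratic algorithms are known for \textsf{Orthogonal Vectors} \cite{AWY15} and for batched $\ell_\infty$ nearest neighbors \cite{Cha17}. Their savings in the exponent tend to zero as $d/\log n$ grows. The low-rank matrices in \cite{Val15,ACW16,AWY15} come from polynomials chosen independently of the input, whereas ours is fitted to the input.

Branching programs and formulas were used as sources of fine-grained hardness in \cite{AHVW16}. Hardness assumptions with a quantifier alternation appear in \cite{AVW16,ABHS22}, and the All-Nodes $k$-Cycle hypothesis of \cite{ADLV23} is also of this kind.

\section{Optimality of the Constants in Theorem~\ref{thm:main}}\label{app:tight}

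We recall the reductions of \cite{Ind01,DKL19}. In \textsf{Orthogonal Vectors}, we are given two sets of $n$ vectors in $\{0,1\}^d$ and ask whether some $u$ in the first is orthogonal to some $v$ in the second. Map $u$ to the data point with coordinates $2-2u_i$, and $v$ to the query point with coordinates $1+2v_i$. Their $\ell_\infty$ distance is $1$ if $u$ and $v$ are orthogonal, and $3$ otherwise. Distinct vectors from the same set map to points at distance $2$. Hence an $n^{2-\delta}\operatorname{poly}(d)$ time algorithm for \textsf{$\alpha$-Nearest Neighbors} with $\alpha<3$, or for \textsf{$\alpha$-Closest Pair} with $\alpha<2$, would solve \textsf{Orthogonal Vectors} in $n^{2-\delta}\operatorname{poly}(d)$ time.

\end{document}
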